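\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notation}{Notation}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bk}{\mathbf k}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
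\DeclareMathOperator{\Trans}{Trans}

\title{The Shimura correspondence for Siegel modular forms of half-integral weight in all degrees and all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ishimoto proved Ibukiyama's conjectures by finding the $A$-parameters of the cusp forms in the plus space of degree 2 and weight $k\ge3$. We classify the Hecke eigenforms in the plus space of every degree, every vector valued weight and either character, including those that are not cuspidal, and we prove multiplicity one. In small weights the answer involves central $L$-values. The main local step determines the $A$-packets of $\Mp_{2n}(\R)$ that contain a given lowest weight module.
\end{abstract}

\section{Introduction}

The correspondence of Shimura \cite{Sh}, in the form given by Kohnen \cite{Ko}, identifies the cusp forms in the plus space of weight $k+\frac12$ with $S_{2k}(\SL_2(\Z))$. Ibukiyama \cite{Ib1,Ib2} conjectured an analogue in degree 2, and Ishimoto \cite{Is} proved it. For $k\ge3$ and even $j\ge0$ there are isomorphisms, compatible with $L$-functions,
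\begin{equation}\label{ish}
\begin{aligned}
S^+_{k-\frac12,j}\bigl(\Gamma_0(4),(\tfrac{-1}{\cdot})\bigr)&\cong S_{j+3,2k-6}(\Sp_4(\Z)),\\
S^+_{k-\frac12,j}(\Gamma_0(4))&\cong S_{j+3,2k-6}(\Sp_4(\Z))\oplus\bigl(S_{2k-4}(\SL_2(\Z))\otimes S_{2k+2j-2}(\SL_2(\Z))\bigr).
\end{aligned}
\end{equation}
They come from a bijection between the eigenforms on the left and certain everywhere unramified $A$-parameters of $\SO_5$. We establish such a bijection in every degree, with no hypothesis on the weight.

Let $\bk=(k_1\ge\dots\ge k_n)\in\Z^n$. Let $M^\delta_\bk$ be the plus space of degree $n$ and weight $(k_1-\frac12,\dots,k_n-\frac12)$, where $\delta=\pm1$ records the character, and let $S^\delta_\bk$ be its cuspidal subspace. In Definition \ref{adm} we single out the \emph{admissible} $A$-parameters by explicit conditions on their real components and root numbers.

\begin{thm}\label{A}
For all $n$, $\bk$ and $\delta$, the space of square-integrable forms in $M^\delta_\bk$ has a basis of Hecke eigenforms $F_\phi$ indexed by the admissible $A$-parameters $\phi=\bigoplus_i\tau_i[d_i]$ of $\SO_{2n+1}$, and $L(s,F_\phi)=L(s,\phi)$.
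\end{thm}

\begin{thm}\label{B}
Put $a=n+1-k_n$. The form $F_\phi$ fails to be cuspidal if and only if $a\ge1$, $\delta=(-1)^{k_n-1}$, $[2a]$ is a summand of $\phi$, and no $L(s,\tau_i)$ vanishes at $s=a-d_i/2$. The remaining $F_\phi$ form a basis of $S^\delta_\bk$.
\end{thm}

\begin{thm}\label{C}
This basis of $S^\delta_\bk$ extends to a basis of Hecke eigenforms of $M^\delta_\bk$. One adds one form for each cuspidal eigenform of lower degree in the image of a power of the Siegel operator, and that image is given by Theorem \ref{Phi}. Two eigenforms in $M^\delta_\bk$ with the same eigenvalues at almost all primes are proportional.
\end{thm}

For $n=2$ we recover \eqref{ish} and find no cusp forms with $k\le2$. The lifting in \eqref{ish} extends as follows, where $\tau_f$ is the representation of $\GL_2(\A)$ attached to an eigenform $f$.

\begin{cor}\label{D}
Let $n\ge2$ and $j\ge0$ be even, let $k$ be any integer, and put $\delta=(-1)^{k-1}$. There is an injective linear map
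\[
S_{2k-n-2}(\SL_2(\Z))\otimes S_{2k+2j-2}(\SL_2(\Z))\longrightarrow S^\delta_{(k+j,k,\dots,k)}
\]
that sends a pair of eigenforms $f\otimes g$ to an eigenform with parameter $\tau_f[n-1]\oplus\tau_g$.
\end{cor}

The main difficulty lies in the range $k_n\le n$. There the real component is not a discrete series, its infinitesimal character is usually singular, and a square-integrable form need not be cuspidal.

Let us recall the earlier work. Ishimoto used the multiplicity formula of Gan and Ichino \cite{GI1,GI2}, which W.-W.~Li \cite{Li} has since proved for all parameters of $\Mp_{2n}$. Li's packets are defined by character identities, so their members still have to be found. Like Arthur's book \cite{Ar}, and hence like \cite{Is}, Li's work assumes the twisted weighted fundamental lemma. Our results share this dependence.

The packets containing a lowest weight module were found by M\oe glin and Renard \cite{MR3} for $\Sp_{2n}(\R)$ in scalar weight, and by Horinaga \cite{Ho} for unitary groups. For applications of Arthur's formula in integral weight, see \cite{CL,At,CT}. Liftings to half-integral weight in higher degree were constructed by Ikeda and Yamana \cite{IY} and by Hayashida \cite{Ha}, who obtained scalar valued cases of Corollary \ref{D} under a nonvanishing assumption. The model for Theorem \ref{Phi} is Weissauer's work \cite{We} in scalar integral weight.

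In \S\ref{s2} we give the definitions, and in \S\ref{s3} we recall Li's results. The key step is \S\ref{s4}. There we treat unipotent parameters by counting $K$-types, and we reach the other parameters by adapting the translation method of M\oe glin and Renard \cite{MR1,MR2}. In \S\ref{s5} we pass to the adeles, using Ishimoto's results at the prime 2, and study Eisenstein series. The proofs are completed in \S\ref{s6}.

\begin{notation}
A half-integer is an element of $\frac12+\Z$, and $Y_a=\{\frac12,\frac32,\dots,a-\frac12\}$. We write $\tau[d]$ for the product of $\tau$ with the $d$-dimensional irreducible representation of $\SL_2(\C)$, and $[d]$ when $\tau$ is the trivial character. The representation of $W_\R$ induced from $re^{i\theta}\mapsto e^{2it\theta}$ is $D_t$. All $L$-functions are products over the finite primes and have centre $\frac12$, except for the completed zeta function $\xi$. Root numbers are denoted by $\epsilon$. Thus $\epsilon(D_x)=(-1)^{x+1/2}$ for a half-integer $x>0$.
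\end{notation}

\section{Main theorem}\label{s2}

\subsection{The plus space}

Let $\rho_\bk$ be the representation of $\GL_n(\C)$ of highest weight $\bk$, and put $\theta(Z)=\sum_{r\in\Z^n}\exp(2\pi i\,{}^trZr)$. The space $M^\delta_\bk$ consists of the holomorphic modular forms on the Siegel half space $\mathfrak H_n$ with
\[
F(\gamma Z)=\Bigl(\frac{\theta(\gamma Z)}{\theta(Z)}\Bigr)^{\delta}\det(CZ+D)^{-\frac{1+\delta}2}\rho_\bk(CZ+D)F(Z),\qquad \gamma=\begin{pmatrix}*&*\\C&D\end{pmatrix}\in\Gamma_0(4),
\]
whose Fourier coefficient at $T$ vanishes unless $\frac14(T-\delta\,r\,{}^tr)$ is half-integral for some $r\in\Z^n$. The space $S^+_{k-\frac12,j}(\Gamma_0(4),(\frac{-1}\cdot)^l)$ of \cite{Is} is $S^\delta_{(k+j,k)}$ with $\delta=(-1)^{k+l-1}$. In degree 0 we put $M^\delta=S^\delta=\C$.

The plus space is isomorphic to a space of Jacobi forms of index 1 and level 1, holomorphic if $\delta=-1$ and skew-holomorphic if $\delta=1$. See \cite[Theorems 6.1 and 7.2]{Ib3}, where the earlier cases are also credited. This defines Hecke operators at all primes. An eigenform has Satake parameters in $\Sp_{2n}(\C)$, and $L(s,F)$ is the associated Euler product of degree $2n$. For $n=2$ it is Ibukiyama's $L$-function at $s+k+j-\frac32$.

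\subsection{Admissible parameters}

An elliptic $A$-parameter of $\SO_{2n+1}$ is a sum $\phi=\bigoplus_i\tau_i[d_i]$ of distinct terms. Here $\tau_i$ is a self-dual cuspidal representation of $\GL_{n_i}(\A)$, symplectic for odd $d_i$ and orthogonal for even $d_i$, and $\sum n_id_i=2n$. Put
\[
L(s,\phi)=\prod_i\prod_{j=1}^{d_i}L(s+\tfrac{d_i+1}2-j,\tau_i),\qquad
\tilde\epsilon_i=\epsilon(\tau_i)^{d_i}\prod_{j\ne i}\epsilon(\tau_i\times\tau_j)^{\min(d_i,d_j)}.
\]

We encode the weight by the set $X=\{x_1>\dots>x_n\}$, where $x_i=k_i-i-\frac12$. The real parameters that concern us have the form
\begin{equation}\label{real}
D_{t_1}[m_1]\oplus\dots\oplus D_{t_h}[m_h]\oplus\phi_u,\qquad t_1\ge\dots\ge t_h>0.
\end{equation}
Here $\phi_u$ is a sum of terms $\chi[2a]$ with $\chi\in\{1,\sgn\}$, and each segment
\[
\Delta_j=\{t_j+\tfrac{m_j-1}2,\ t_j+\tfrac{m_j-3}2,\ \dots,\ t_j-\tfrac{m_j-1}2\}
\]
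consists of half-integers.

\begin{defn}\label{adm}
The parameter \eqref{real} is \emph{compatible} with $(X,\delta)$ in the following two cases.
\begin{enumerate}
\item[(I)] $\phi_u=0$, and $X$ is the disjoint union of the $\Delta_j$.
\item[(II)] $\phi_u=\chi_1[2a_1]\oplus\chi_2[2a_2]$ with $a_1\ge a_2\ge0$, $a_1\ge1$ and $\chi_1(-1)=\delta(-1)^{n-a_1}$. The sets $\Delta_j$ and $Y_{a_2}$ are pairwise disjoint, and their union $A$ consists of positive numbers. Moreover, one of the following holds.
\begin{itemize}
\item $X=A\cup(-Y_{a_1})$. We then put $\nu=1$.
\item $Y_{a_1}\not\subset A$, and $X$ is obtained from $A\cup(-Y_{a_1})$ on replacing $-y$ by $y$, where $y=\min(Y_{a_1}\setminus A)$. We then put $\nu=-1$.
\end{itemize}
\end{enumerate}
Let $p(x)$ be the number of elements of $\bigcup_j\Delta_j$ greater than $x$. We attach signs to the nonzero summands by
\begin{gather*}
\eta_X(D_{t_j}[m_j])=\prod_{x\in\Delta_j}\delta(-1)^{p(x)},\qquad \eta_X(\chi_2[2a_2])=(-1)^{a_2(a_2+1)/2},\\
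\eta_X(\chi_1[2a_1])=\nu\cdot\bigl(\chi_1\chi_2(-1)\bigr)^{a_2}\cdot(-1)^{a_2(a_2+1)/2},
\end{gather*}
and extend $\eta_X$ multiplicatively to sums. An elliptic parameter $\phi$ is \emph{admissible} for $(\bk,\delta)$ if it is unramified at every prime, $\phi_\infty$ is compatible with $(X,\delta)$, and $\eta_X(\tau_{i,\infty}[d_i])=\tilde\epsilon_i$ for all $i$.
\end{defn}

\subsection{The Siegel operator}

Let $\Phi F(Z)=\lim_{y\to\infty}F(\diag(Z,iy))$, so that $S^\delta_\bk=\ker\Phi$. Let $0\le m<n$ and $r=n-m$. Then $\Phi^r$ maps $M^\delta_\bk$ to $M^\delta_{(k_1,\dots,k_m)}$. The action of $\GL_n(\Z)$ on Fourier coefficients shows that this map is zero unless
\begin{equation}\label{nec}
k_{m+1}=\dots=k_n=:k\quad\text{and}\quad\delta=(-1)^{k-1}.
\end{equation}
Assume \eqref{nec}, and let $G\in S^\delta_{(k_1,\dots,k_m)}$ be an eigenform with parameter $\phi_0=\bigoplus_i\tau_i[d_i]$. Put
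\[
a=n+1-k,\qquad b=k-m-1,\qquad \kappa=(-1)^{b(b+1)/2}\prod_{d_i<2b}\epsilon(\tau_i).
\]
Note that $a+b=r$. Consider the following condition.
\begin{enumerate}
\item[(N)] No $L(s,\tau_i)$ vanishes at $s=c-d_i/2$ for an integer $c$ with $|\min(a,b)|<c\le\max(a,b)$.
\end{enumerate}

\begin{thm}\label{Phi}
\begin{enumerate}
\item[(1)] If $b\le0$, then $G\in\Phi^rM^\delta_\bk$ if and only if (N) holds and either $b=0$ or $[-2b]$ is a summand of $\phi_0$.
\item[(2)] If $0<b\le a$, then $G\in\Phi^rM^\delta_\bk$ if and only if $\kappa=1$ and (N) holds.
\item[(3)] If $b>a$, then $G\notin\Phi^rM^\delta_\bk$ if and only if $a\ge\max(0,b-2)$, $\kappa=-1$ and (N) holds.
\end{enumerate}
\end{thm}

\section{The multiplicity formula for $\Mp_{2n}$}\label{s3}

All parameters are taken relative to the character $\psi$ of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi i\delta x}$.

\subsection{Local $A$-packets}

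We work over a completion of $\Q$. For an $L$-parameter $\varphi$ and a character $\eta$ of its component group, let $I(\varphi,\eta)$ be the standard module of $\Mp_{2n}$ given by \cite{AB,GS}. Let $J_\varphi$ be the stable standard character of the split group $\SO_{2n+1}$. Arthur's stable character for a local $A$-parameter $\phi$ is
\[
\Theta_\phi=\sum_\varphi n(\phi,\varphi)J_\varphi .
\]
The integers $n(\phi,\varphi)$ express the twisted character of the representation of $\GL_{2n}$ attached to $\phi$ in terms of standard modules, with the Whittaker normalization \cite[\S2.2]{Ar}. The $L$-parameter $\varphi_\phi$ of that representation has coefficient 1.

Let $\phi=\phi'\oplus\phi''$ be a decomposition into symplectic parameters. Write $\eta(\phi'')$ for the value of a character $\eta$ at the element that is $1$ on $\phi'$ and $-1$ on $\phi''$. Let $s_\phi$ be the image of $-1\in\SL_2(\C)$, and put $\epsilon(\tau[d])=\epsilon(\tau)^d$. Li \cite{Li} proves that there are semisimple representations $\pi_{\phi,\eta}$ such that, for all decompositions,
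\begin{equation}\label{ecr}
T(\phi',\phi''):=\epsilon(\phi'')\Trans(\Theta_{\phi'}\otimes\Theta_{\phi''})=\sum_\eta\eta(s_\phi)\,\eta(\phi'')\,\pi_{\phi,\eta}.
\end{equation}
Here $\Trans$ is the endoscopic transfer from a product of two odd orthogonal groups. The constituents of the $\pi_{\phi,\eta}$ form the packet $\Pi_\phi$. For an $L$-parameter the same identity holds with the standard modules. Therefore
\begin{equation}\label{std}
T(\phi',\phi'')=\sum_{\varphi',\varphi'',\eta}n(\phi',\varphi')\,n(\phi'',\varphi'')\,\epsilon(\phi'')\,\epsilon(\varphi'')\,\eta(\varphi'')\,I(\varphi'\oplus\varphi'',\eta).
\end{equation}

\begin{lem}\label{unr}
Let $\phi$ be the localization of an elliptic parameter at a prime, possibly 2. An irreducible representation $\pi$ with unramified $L$-parameter $\varphi$ lies in $\Pi_\phi$ if and only if $\varphi=\varphi_\phi$. It then occurs once, with the trivial character.
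\end{lem}

\begin{proof}
The Langlands exponent of $\pi$ is the exponent of its cuspidal support, so it has the greatest length possible for that support. Every constituent of a standard module other than its Langlands quotient has a shorter exponent than that quotient. Hence $\pi$ occurs in no standard module but its own. The same holds for general linear groups, so an unramified $\varphi'$ with $n(\phi',\varphi')\ne0$ equals $\varphi_{\phi'}$.

By \eqref{std}, the coefficient of $\pi$ in every $T(\phi',\phi'')$ is therefore 1 if $\varphi=\varphi_\phi$, and 0 otherwise. Now invert \eqref{ecr}.
\end{proof}

\subsection{The real place}

Let $K$ be the inverse image of $\U(n)$ in $\Mp_{2n}(\R)$. For a half-integral infinitesimal character, the parametrization of \cite{AB} says that $I(\varphi,\eta)$ is induced from the following data.
\begin{itemize}
\item A pair $\chi|\cdot|^{\pm y}$ gives a character of the cover of $\GL_1$. Its restriction to the compact part is $\chi\det^{\delta/2}$.
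\item A pair $D_t|\cdot|^{\pm u}$ with $u>0$ gives a discrete series of $\GL_2$, twisted in the same way.
\item The summands $D_{y_1},D_{y_2},\dots$, with $y_1\ge y_2\ge\cdots$, give the limit of discrete series whose Harish-Chandra parameter has entries $\varepsilon_iy_i$, where
\begin{equation}\label{ds}
\eta(D_{y_i})=\delta(-1)^{i-1}\varepsilon_i .
\end{equation}
\end{itemize}

We use three further results of \cite{Li}, for $\phi$ of the form \eqref{real}.
\begin{enumerate}
\item[(P1)] The members of $\Pi_\phi$ are unitary and have the infinitesimal character of $\phi$.
\item[(P2)] If $\pi_{\phi,\eta}$ contains a $K$-type $(l_1,\dots,l_n)$, then $\eta(\phi)\epsilon(\phi)=(-1)^{\sum(l_i-\delta/2)}$. This is the formula for the central character.
\item[(P3)] If $\phi=\phi_u$, then $\Pi_\phi$ is multiplicity free \cite[\S9.4]{Li}.
\end{enumerate}

The transfer preserves infinitesimal characters. It matches classes with eigenvalues $(g',g'')$ to classes with eigenvalues $(g',-g'')$. Hence, for a finite dimensional representation $V$ of $\Sp_{2n}$,
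\begin{equation}\label{tens}
\Trans(\Xi)\otimes V=\Trans(\Xi\otimes V^!),
\end{equation}
where $V^!$ is the virtual representation with character $\operatorname{tr}V(g',-g'')$.

\subsection{The multiplicity formula}

\begin{thm}[Li \cite{Li}]\label{mf}
The genuine discrete spectrum of $\Mp_{2n}$ is the direct sum of the representations $\bigotimes_v\pi_{\phi_v,\eta_v}$. Here $\phi$ runs over the elliptic $A$-parameters, and $(\eta_v)$ runs over the families, trivial almost everywhere, with $\prod_v\eta_v(\tau_{i,v}[d_i])=\tilde\epsilon_i$ for all $i$.
\end{thm}

We have written Arthur's sign character in the form used in \cite{CL}.

\section{Lowest weight modules in real $A$-packets}\label{s4}

For a set $X=\{x_1>\dots>x_n\}$ of half-integers, let $V_X$ be the $K$-type of highest weight $(x_i+i)_i$. Let $N(X)$ be the generalized Verma module generated by $V_X$ with $\fp^-V_X=0$, and let $L(X)$ be its irreducible quotient. Both have infinitesimal character $X$. This section proves the following theorem.

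\begin{thm}\label{loc}
Let $\phi$ have the form \eqref{real}. Then $L(X)\in\Pi_\phi$ if and only if $\phi$ is compatible with $(X,\delta)$. In that case $L(X)$ occurs once, with the character $\eta_X$.
\end{thm}

\subsection{Characters of lowest weight modules}

Let $v$ be a vector of type $V_X$ in a unitary module with real infinitesimal character $\lambda$. The Casimir operator gives, for a suitable basis $(Z_\alpha)$ of $\fp^-$,
\begin{equation}\label{cas}
\sum_\alpha\|Z_\alpha v\|^2=(|X|^2-|\lambda|^2)\,\|v\|^2 .
\end{equation}
Thus $|X|\ge|\lambda|$. In the case of equality, the multiplicity of $V_X$ is that of $L(X)$.

In the Grothendieck group of lowest weight modules we write $N(X)$ as an exterior product $e_X=e_{x_1}\wedge\dots\wedge e_{x_n}$. Its $K$-character is
\[
\det(q_j^{x_i+n})\Big/\Bigl(\prod_{i<j}(q_i-q_j)\prod_{i\le j}(1-q_iq_j)\Bigr).
\]
The lowest weight Weil representation $\omega_a^+\oplus\omega_a^-$ of $\Mp_{2a}(\R)$ has $K$-character $\prod_jq_j^{1/2}/(1-q_j)$. A Vandermonde determinant therefore gives
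\[
\omega_a^++\omega_a^-=(e_{-1/2}+e_{1/2})\wedge\dots\wedge(e_{1/2-a}+e_{a-1/2}).
\]
The terms with an even number of positive indices make up $\omega_a^+$.

For $q=(q_1,\dots,q_h)$, consider the $\theta$-stable parabolic subalgebra whose Levi subgroup covers $\prod_j\U(m_j-q_j,q_j)\times\Sp_{2n_0}(\R)$, with the factors in this order. We choose the signs so that $q=0$ is the holomorphic case. Let $\rho$ be a representation of $\Mp_{2n_0}(\R)$. We write $\cR_q(t;\rho)$ for the Euler characteristic of cohomological induction from $\rho$ and characters of the unitary factors. The characters are chosen to contribute $\Delta_1,\dots,\Delta_h$ to the infinitesimal character, and the middle degree is counted positively.

In the good range $\cR_q$ takes irreducible modules to irreducible modules \cite[Ch.~VIII]{KV}. If $\rho$ is a lowest weight module, the generalized Blattner formula \cite[Ch.~V]{KV} gives, for all $t$,
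\begin{equation}\label{wedge}
\cR_0(t;\rho)=e_{\Delta_1}\wedge\dots\wedge e_{\Delta_h}\wedge\rho .
\end{equation}
Indeed, the weights of the centre of $K$ are bounded below, so all constituents are lowest weight modules and it suffices to compare $K$-characters. For $\rho=N(X')$ these agree because $\fp^+=(\mathfrak l\cap\fp^+)\oplus(\mathfrak u\cap\fp)$.

The next formulas are cases of Enright's \cite{En}. We give a direct proof.

\begin{lem}\label{char}
(1) If $-x\in X$ for every negative $x\in X$, then $e_X=L(X)$.

(2) Let $A$ be a set of positive half-integers. Then $e_A\wedge\omega_a^\nu=0$ if $\nu=-1$ and $Y_a\subset A$. Otherwise $e_A\wedge\omega_a^\nu=L(X)$, where $X$ is formed from $A$, $a_1=a$ and $\nu$ as in Definition \ref{adm}.
\end{lem}

\begin{proof}
(1) Any other constituent $L(X')$ of $N(X)$ would have the same infinitesimal character and a larger sum of entries. There is no such $X'$.

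(2) The vanishing is clear, and otherwise $e_X$ is the term with the least sum of entries. So it suffices to show that the class is irreducible or zero. If the elements of $A$ are large, this follows from \eqref{wedge}. We now lower one element $x\ge\frac32$ of $A$ to $x-1\notin A$.

Tensoring with $\C^{2n}$ and projecting to the new infinitesimal character acts as the derivation with $e_x\mapsto e_{x-1}$ and $e_{-x}\mapsto e_{1-x}$. This derivation kills $\omega_a^\nu$, so it takes the old class to the new one. If $x\notin Y_a$, it is a translation to the closure of a facet, and it takes an irreducible module to an irreducible module or zero \cite[Ch.~VII]{KV}.

If $x\in Y_a$, the multiplicities of $(x-1,x)$ in the infinitesimal character change from $(1,2)$ to $(2,1)$. On the corresponding exterior products, the derivation and the one in the opposite direction are inverse to each other. Both come from exact functors, so they preserve irreducibility.
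\end{proof}

\subsection{Unipotent parameters}

A module with real infinitesimal character $\lambda$ is \emph{weakly unipotent} if no infinitesimal character shorter than $\lambda$ occurs in its tensor product with a finite dimensional representation.

\begin{prop}\label{unip}
If $\phi=\phi_u$, then all members of $\Pi_\phi$ are weakly unipotent, and Theorem \ref{loc} holds.
\end{prop}

\begin{proof}
For orthogonal groups, weak unipotence is proved in \cite{MR2}. By \eqref{tens}, no shorter infinitesimal character occurs in $T(\phi',\phi'')\otimes V$. By \eqref{ecr}, the same is true of $\pi_{\phi,\eta}\otimes V$. This proves the first assertion.

\emph{The candidates.} The entries $\pm\frac12$ occur at most twice in a set $X$, so we may assume $\phi=\chi_1[2a]\oplus\chi_2[2b]$ with $a\ge b\ge0$. Let $L(X)\in\Pi_\phi$. Then $X$ contains $\pm Y_b$, and exactly one of $\pm y$ for each half-integer $b<y<a$.

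If $X'$ is obtained from $X$ by lowering $j$ entries by 1, and its entries are distinct, then $L(X')$ occurs in $L(X)\otimes\wedge^j\C^{2n}$. Suppose that $X$ contains some $y\ge b+\frac32$, and take the least one. If $y-1\notin X$, lower $y$. Otherwise $y=b+\frac32$ and $-b-\frac12\notin X$, and we lower all of $y,y-1,\dots,\frac12-b$. Both operations shorten $X$, which is impossible.

Hence $L(X)$ is one of the modules $L^\nu=e_{Y_b}\wedge\omega_a^\nu$, where $L^-=0$ if $a=b$. Put $W_j=\wedge^j\C^n\otimes\det^{b+1/2}$. The lowest $K$-types of $L^+$ and $L^-$ are $W_0$ and $W_{2b+1}$.

Let $T=T(\chi_1[2a],\chi_2[2b])$. By (P3), the coefficient of $L^\nu$ in $T$ is zero if $L^\nu\notin\Pi_\phi$, and it is $\eta(\chi_1[2a])$ if $L^\nu$ occurs with character $\eta$. By \eqref{cas}, this coefficient is the multiplicity of the lowest $K$-type of $L^\nu$ in $T$. We compute it from \eqref{std}.

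\emph{The standard modules.} The weights of $\SO(2)\subset\GL_2(\R)$ on $W_j$ are $0$ and $\pm1$. So a module induced from data containing a discrete series of $\GL_2$ contains no $W_j$. This also excludes limits of discrete series with a repeated $y_i$. Modulo terms with a $\GL_2$ factor, Zuckerman's formula for a one dimensional representation \cite[\S9.4]{Vo1} reads
\[
\Theta_{\chi[2a]}\equiv\sum_{I\subset Y_a}\Bigl(\prod_{x\in I}(-1)^{x+\frac12}\Bigr)J_{\varphi_I},\qquad
\varphi_I=\bigoplus_{x\in I}D_x\oplus\bigoplus_{y\in Y_a\setminus I}\chi^{(y)}\bigl(|\cdot|^y\oplus|\cdot|^{-y}\bigr),
\]
where $\chi^{(y)}=\chi\sgn^{\#\{x\in I\,:\,x>y\}}$. Indeed, let $w$ be the shuffle that moves $I$ to the end of $(a-\frac12,\dots,\frac12)$. The coefficient is $(-1)^{\ell(w)+|I|(|I|+1)/2}$, and the powers of $\sgn$ are those of the algebraic character $w\rho-\rho$. The relevant terms of $T$ are thus indexed by $I'\subset Y_a$ and $I''\subset Y_b$.

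\emph{Reduction to scalar $K$-types.} Put $u=0$ if $\chi_1(-1)=\delta(-1)^b$, and $u=1$ otherwise. Let $\mu_j(a)$ be the multiplicity of $W_j$ in $T$. By Blattner's formula, every $K$-type of a discrete series has an entry of absolute value at least $y_1+1$. So for $a\ge b+2$ only terms with $a-\frac12\notin I'$ contribute, and Frobenius reciprocity gives
\[
\mu_j(a)=\mu_{j-u}(a-1).
\]
By \eqref{cas}, $\mu_j(a)=0$ for $j>2b+1$. If $u=1$ and $a>b$, it follows that $\mu_j(a)=\mu_{j+i}(a+i)=0$ for large $i$, as required. If $u=0$ and $a>b$, then $\mu_{2b+1}(a)=\mu_{2b+1}(b+1)$. It remains to find the multiplicity of $\det^{c+1/2}$ when $c=b$, and when $c=a=b+1$ and $u=0$.

\emph{The count.} Define $\chi_0$ by $\chi_0(-1)=\delta(-1)^c$. A discrete series containing $\det^{c+1/2}$ is holomorphic \cite{Shm}. Also, $\Sym(\fp^+)$ is the multiplicity free sum of the $K$-types with even nonnegative entries. Hence $(I',I'')$ contributes, with multiplicity one, exactly when
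\begin{itemize}
\item $I'$ and $I''$ are disjoint and $I=I'\cup I''\subset Y_c$;
\item each $x\in I$ has an even number of elements of $Y_c\setminus I$ above it;
\item all the characters $\chi_1^{(y)}$ and $\chi_2^{(y)}$ that occur are equal to $\chi_0$.
\end{itemize}
By \eqref{ds}, we then have $\eta(D_x)=\chi_0(-1)\epsilon(D_x)$ for $x\in I$. So $\epsilon(\varphi'')\eta(\varphi'')=\chi_0(-1)^b$, and the contribution is
\[
\bigl(\chi_0\chi_2(-1)\bigr)^b\prod_{x\in I}(-1)^{x+1/2}.
\]

Assign the half-integers to $I'$, to $I''$ or to neither, from the top down. Suppose that $Y_j$ remains, with $j\le b$, that both current characters equal $\chi_0$, and that an even number of elements of $Y_c$ have been omitted. Let $w_j$ be the sum of $\prod_{x\in I\cap Y_j}(-1)^{x+1/2}$ over the possible completions.

The next two elements must receive the same assignment, so $w_j=(-1-1+1)w_{j-2}$. Since $w_0=1$ and $w_1=-1$, we get $w_j=(-1)^{j(j+1)/2}$. If instead exactly one current character differs from $\chi_0$ and $j\ge1$, the next assignment is forced, and the sum is again $(-1)^jw_{j-1}=w_j$. If both differ, the sum is 0.

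For $a=b$, label the summands so that $u=0$ whenever possible. The coefficient of $L^+$ is then 0 for $u=1$, and $(\chi_1\chi_2(-1))^bw_b$ for $u=0$. For $c=a=b+1$ we have $\chi_0=\chi_1\sgn$, which forces $b+\frac12\in I'$. The coefficient of $L^-$ is therefore $(-1)^b(-1)^{b+1}=-1$ times that of $L^+$. This gives $\eta(\chi_1[2a])$. Finally, (P2) gives $\eta(\phi)=\nu\,(\chi_1\chi_2(-1))^b$, so $\eta(\chi_2[2b])=w_b$.
\end{proof}

\subsection{Very regular parameters}

The following product formula belongs to the method of \cite{AMR,MR1}.

\begin{lem}\label{prod}
Let $\phi_1=D_t[m]$, with $t$ large in terms of $m$ and $\phi_0$. Then
\[
\Theta_{\phi_1\oplus\phi_0}=\sum_{\varphi_1,\varphi_0}n(\phi_1,\varphi_1)\,n(\phi_0,\varphi_0)\,J_{\varphi_1\oplus\varphi_0}.
\]
\end{lem}

\begin{proof}
Write $I(\varphi)$ and $\pi(\varphi)$ for the standard and irreducible modules of a general linear group. Let $\varphi_i$ range over the parameters reached from $\varphi_{\phi_i}$ by repeatedly taking constituents of standard modules. Their exponents are bounded independently of $t$, so $\varphi_1$ is a sum of terms $D_{t'}|\cdot|^u$ with $t'-t$ bounded. For large $t$, the product of such a term with a summand of $\varphi_0$ is irreducible \cite{SV}.

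Hence the intertwining operator $I(\varphi_1)\times I(\varphi_0)\to I(\varphi_0)\times I(\varphi_1)$, normalized by Shahidi's local coefficient, is regular and invertible and preserves Whittaker functionals. It follows that $I(\varphi_1)\times I(\varphi_0)=I(\varphi_1\oplus\varphi_0)$. Taking the image of the long intertwining operator gives $\pi(\varphi_1)\times\pi(\varphi_0)=\pi(\varphi_1\oplus\varphi_0)$.

The local coefficient depends only on $\gamma$-factors and central characters, which do not change as the $\varphi_i$ vary. So the normalized operator is compatible with passage to subquotients. Composed with the twisted actions on the two factors, it gives the Whittaker normalized action on the product, up to a constant. The matrix of twisted multiplicities for the sums $\varphi_1\oplus\varphi_0$ is thus the tensor product of the matrices for the factors, and the same holds for its inverse.
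\end{proof}

Let $\phi$ be as in \eqref{real}. Choose even integers $N_1\gg\dots\gg N_h\gg0$, and write a subscript $+$ when each $t_j$ is replaced by $t_j+N_j$. Distribute the summands of $\phi$ between $\phi'$ and $\phi''$, and let $S$ be the set of indices $j$ assigned to $\phi''$. Put
\[
M_j=m_1+\dots+m_j,\qquad \eta_j=\prod_{i=M_{j-1}}^{M_j-1}\delta(-1)^i,\qquad \delta'=\delta(-1)^{M_h}.
\]
Let $T_u$ be $T(\phi_u',\phi_u'')$ formed with $\delta'$ in place of $\delta$.

\begin{prop}\label{reg}
There are signs $c_q$, independent of the decomposition, such that
\begin{equation}\label{far}
T(\phi'_+,\phi''_+)=\sum_qc_q\prod_{j\in S}\bigl((-1)^{q_j}\eta_j\bigr)\ \cR_q(t+N;T_u).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{prod}, the parameters in \eqref{std} are sums $\varphi_1\oplus\dots\oplus\varphi_h\oplus\varphi_0$, and their coefficients factor. By \cite{AMR}, the $\varphi_j$ with $j\ge1$ are indexed by the involutions of $\Delta_j+N_j$. A fixed point $x$ gives $D_x$, and a transposition $(x,x')$ gives $D_{(x+x')/2}|\cdot|^{\pm(x-x')/2}$. Up to a common sign, their coefficients are those of Zuckerman's formula for a character of $\U(m_j-q_j,q_j)$.

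By \eqref{ds}, a character $\eta$ attaches a sign $\varepsilon_i$ to each fixed point. Let $q_j$ be the number of transpositions plus the number of negative signs. The signed involutions with given $q_j$ index the standard modules in Zuckerman's formula for $\U(m_j-q_j,q_j)$.

In the good range, cohomological induction takes standard modules to standard modules, and it twists the character of the Cartan subgroup by $\wedge^{\rm top}(\mathfrak u\cap\fp)$ on the compact part; see \cite{SV} and \cite[Ch.~XI]{KV}. On $\U(n_0)$ this twist is $\det^{\sum(m_j-2q_j)}$. Moreover, the number of fixed points is congruent to $m_j$ modulo 2. These two facts replace $\delta$ by $\delta'$, in the characters of $\GL_1$ and in \eqref{ds} respectively. So $I(\varphi,\eta)$ is induced from the above standard modules of the unitary groups and from $I(\varphi_0,\eta|_{\varphi_0})$, formed with $\delta'$.

If the $j$-th involution has $f$ transpositions, then \eqref{ds} gives
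\[
\eta(\varphi_j)=\bigl(\delta(-1)^{M_{j-1}}\bigr)^{m_j}(-1)^{\binom{m_j-2f}2+q_j-f}=(-1)^{q_j}\eta_j .
\]
Also $\epsilon(\varphi_j)=\epsilon(D_{t_j+N_j})^{m_j}$, so these root numbers cancel in \eqref{std}. For fixed $q$, Zuckerman's formula now sums the standard modules of each unitary group to a character, up to sign. The remaining sum is $T_u$.
\end{proof}

\subsection{Translation}

Let $\mu$ be the weight in which each $N_j$ is repeated $m_j$ times, followed by zeros. Let $\mathrm{pr}$ be the projection to the infinitesimal characters with the same length as that of $\phi$. The next argument is Vogan's \cite{Vo2}.

\begin{lem}\label{trans}
Let $\rho$ be weakly unipotent. Let $V$ be a virtual finite dimensional representation whose weights lie in the convex hull of the signed permutations of $\mu$, and in which $-\mu$ has multiplicity one. Then
\[
\mathrm{pr}\bigl(\cR_q(t+N;\rho)\otimes V\bigr)=\cR_q(t;\rho).
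\]
If $V$ is a true representation, this is an isomorphism in each cohomological degree. The same holds for products of odd orthogonal groups.
\end{lem}

\begin{proof}
Move $V$ inside the induction and filter it by irreducible representations of the Levi subgroup. Let $\beta$ be a weight of one of these, and let $\bar\beta$ be its projection to the centre. The central part of the infinitesimal character is $t+\mu+\bar\beta$, where $t$ is viewed as a weight in the same way as $\mu$. Since $t$ is dominant, $\langle t,\mu+\bar\beta\rangle\ge0$. So the central part is longer than $t$ unless $\bar\beta=-\mu$, which forces $\beta=-\mu$. The semisimple part does not become shorter, by weak unipotence. Only the line of weight $-\mu$ therefore survives the projection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
We use two results on orthogonal groups. By \cite{MR1,MR2}, $\Theta_{\phi_+}$ is an integral combination of modules $\cR_q(t+N;\rho)$ with $\rho$ weakly unipotent. By \cite[\S4.1]{MR2}, $\Theta_\phi$ is obtained from it on multiplying by the Weyl orbit sum of $-\mu$ and projecting to the infinitesimal character of $\phi$. By Lemma \ref{trans}, $\Theta_\phi$ is then the same combination of the $\cR_q(t;\rho)$.

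Apply this to $\phi'$ and $\phi''$, and let $V$ be the representation of $\Sp_{2n}$ of highest weight $\mu$. As the $N_j$ are even, the lemma applies to $V^!$ and the root numbers are unchanged. Hence \eqref{tens} gives
\[
T(\phi',\phi'')=\mathrm{pr}\bigl(T(\phi'_+,\phi''_+)\otimes V\bigr).
\]
By Proposition \ref{unip} and the lemma, \eqref{far} therefore remains true with $N=0$.

Let $\rho\in\Pi_{\phi_u}$, the packet being formed with $\delta'$. Since $\rho$ is unitary and weakly unipotent and $t$ is weakly fair, $\cR_q(t;\rho)$ is concentrated in the middle degree and is unitary; see \cite{Vo2} and \cite[Ch.~XII]{KV}. Suppose that it contains a lowest weight module $L$. Then $L$ is a direct summand of $\cR_q(t+N;\rho)\otimes V$. So the irreducible unitary module $\cR_q(t+N;\rho)$ embeds in $L\otimes V$, and it is itself a lowest weight module. All entries of its $K$-types are then nonnegative.

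If $q\ne0$, or if $\rho$ is not a lowest weight module, the bottom layer of $\cR_q(t+N;\rho)$ has a $K$-type with a negative entry once $N$ is large. So neither case occurs. By \eqref{wedge}, the lowest weight part of $T(\phi',\phi'')$ is thus
\[
c_0\prod_{j\in S}\eta_j\cdot e_{\Delta_1}\wedge\dots\wedge e_{\Delta_h}\wedge(\text{lowest weight part of }T_u).
\]

If $\phi_u=0$, the product is nonzero exactly when the segments are disjoint. Their centres are positive, so Lemma \ref{char}(1) gives case (I).

Otherwise Proposition \ref{unip} requires $\chi_1(-1)=\delta'(-1)^{a_2}=\delta(-1)^{n-a_1}$ and supplies the terms $e_{Y_{a_2}}\wedge\omega^\nu_{a_1}$. A segment with a negative element contains both $\frac12$ and $-\frac12$, so its product with $\omega_{a_1}^\nu$ is zero. Lemma \ref{char}(2) now gives case (II).

In both cases the coefficient of $L(X)$ is a fixed sign times $\eta_X(\phi'')$. By \eqref{ecr}, $L(X)$ occurs once, with character $\eta_X$.
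\end{proof}

\section{Adelic lifts and Eisenstein series}\label{s5}

\subsection{The adelic lift}

Let $\Omega=\bigotimes_p\Omega_p$ be the space of vectors fixed by the integral Heisenberg group in the finite part of the Schr\"odinger--Weil representation attached to $\psi$. It is a representation of dimension $2^n$ of the inverse image of $\Sp_{2n}(\hat\Z)$. By a \emph{form of type $X$} we mean a map from $V_X\otimes\Omega$ to the genuine automorphic forms that is equivariant for the maximal compact subgroup. The theta expansion of Jacobi forms identifies $M^\delta_\bk$ with the forms of type $X$ that are killed by $\fp^-$.

By \cite[Theorems 5.2--5.5]{Is}, an irreducible $\pi_p$ contains $\Omega_p$ once if its $L$-parameter is unramified, and does not contain it otherwise. This holds for all $n$ and includes $p=2$.

\begin{proof}[Proof of Theorem \ref{A}]
The space of square-integrable forms has one line for each occurrence in the discrete spectrum of a representation $L(X)\otimes\bigotimes_p\pi_p$ with all $\pi_p$ unramified. Let $\phi$ be its parameter. The infinitesimal character of $\phi_\infty$ is $X$, so the exponents of $\tau_{i,\infty}$ lie in $\frac12\Z$. They have absolute value less than $\frac12$, since $\tau_{i,\infty}$ is unitary and generic. Thus they vanish, and $\phi_\infty$ has the form \eqref{real}. Now apply Theorem \ref{mf}, Lemma \ref{unr} and Theorem \ref{loc}.
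\end{proof}

Let $P_0\subset P$ be the standard parabolic subgroups with Levi subgroups $\GL_1^r\times\Sp_{2m}$ and $\GL_r\times\Sp_{2m}$. By the Fourier expansion, the constant term of a holomorphic $F$ along $P$ is a character of the cover of $\GL_r$ times $\Phi^rF$. So $F$ has cuspidal components only along groups of the form $P_0$. The decomposition by cuspidal support \cite[III.3]{MW} gives
\begin{equation}\label{dec}
M^\delta_\bk=S^\delta_\bk\oplus\bigoplus_{m<n}\bigoplus_GM(G),
\end{equation}
where $G$ runs over an eigenbasis of $S^\delta_{(k_1,\dots,k_m)}$. Each $M(G)$ is Hecke stable, and $\Phi^r$ maps it injectively to $\C G$. Thus $G\in\Phi^rM_\bk^\delta$ if and only if $M(G)\ne0$. We then call the preimage of $G$ in $M(G)$ its \emph{lift}.

From now on we use the notation of Theorem \ref{Phi}. For $\lambda\in\C^r$, the representation induced from $|\cdot|^{\lambda_1},\dots,|\cdot|^{\lambda_r}$ and $G$ has a unique normalized section $f_\lambda$ of type $X$. At the real place this is because $V_X$ and $L(x_1,\dots,x_m)$ have only the type $V^0=V_{\{x_1,\dots,x_m\}}$ in common, each with multiplicity one. The section $f_\mu$ with
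\[
\mu=(\hf-a,\ \tfrac32-a,\ \dots,\ b-\hf)
\]
is the holomorphic function $G(Z_1)$, where $Z_1$ is the upper left $m\times m$ block of $Z$.

An automorphic form with no cuspidal component is zero. Hence a lift is the same as a form of type $X$ that is concentrated on $P_0$ and has constant term $f_\mu$. By Langlands' criterion, it is square-integrable exactly when all partial sums of $\mu$ are negative, that is, when $a>b$.

\subsection{The intertwining operators}

The simple reflections act on the sections $f_\lambda$ through scalars $C_0(\lambda_i-\lambda_{i+1})$ and $C(\lambda_r)$. Here $C_0(s)=\xi(s)/\xi(s+1)$, and $C(s)C(-s)=1$.

\begin{lem}\label{cfun}
Up to an entire factor without zeros,
\[
C(s)=\frac{\Gamma(s)}{\Gamma\bigl(\frac{s+b+3/2}2\bigr)\Gamma\bigl(\frac{s-b+1/2}2\bigr)}\prod_{i=1}^m\frac1{s+x_i}\cdot\frac{L(s,\phi_0)\,\zeta(2s)}{L(s+1,\phi_0)\,\zeta(2s+1)} .
\]
\end{lem}

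\begin{proof}
The last factor is the Gindikin--Karpelevich formula. The rank one integrals that it needs, including those at $p=2$, are computed in the proof of \cite[Theorem 5.5]{Is}.

At the real place we may take $r=1$. Put $l=k-\frac12$ and $2\sigma=s+m+1-l$, and let $\rho^0$ be the action of $\GL_m$ on $V^0$. We apply the operator to the function
\[
(\det\operatorname{Im}Z/\det\operatorname{Im}Z_1)^\sigma\,\rho^0\bigl((Z_1+i)/2i\bigr)^{-1}v,\qquad v\in V^0,
\]
evaluate at $Z=i$, and take the trace on $V^0$.

An element $(\alpha,\beta,x)\in\R^m\times\R^m\times\R$ of the unipotent radical sends $i$ to $\left(\begin{smallmatrix}i&w\\{}^tw&\tau\end{smallmatrix}\right)$, where $w=\beta+i\alpha$ and $\tau=i+x+{}^tw\alpha$. After the inversion in $\tau$, the $V^0$-component of the integrand is
\[
(1+x^2+2R)^{-\sigma}(i+x)^{-l}\,\rho^0\Bigl(\bigl(1-\tfrac{\alpha\,{}^tw}\tau\bigr)\bigl(1-\tfrac{w\,{}^tw}{2i\tau}\bigr)^{-1}\Bigr)v,\qquad R=\hf|w|^2 .
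\]
The matrix has eigenvalues $1,\dots,1$ and $u=(1-ix)/(1-ix+R)$. By Weyl's character formula, its trace is a constant multiple of
\[
(1-u)^{1-m}\sum_i\frac{u^{x_i+m}}{\prod_{j\ne i}(x_i-x_j)} .
\]
The measure is $R^{m-1}dR\,dx$. For large $s$, rotate the contour to $R=(1-ix)y$ with $y>0$, so that $u=1/(1+y)$. Cauchy's beta integral gives
\[
\int_\R(1-ix)^{m-l-\sigma}(1+2y+ix)^{-\sigma}dx=\frac{2\pi\,(2+2y)^{-s}\,\Gamma(s)}{\Gamma(\sigma+l-m)\,\Gamma(\sigma)} .
\]
The integral over $y$ then gives $\sum_i(s+x_i)^{-1}\prod_{j\ne i}(x_i-x_j)^{-1}=\pm\prod_i(s+x_i)^{-1}$. For $m=0$ only the integral over $x$ occurs.
\end{proof}

Put $\tilde C(s)=C(s)/\xi(2s)$. For a half-integer $y>\max(0,-b)$, put $e(y)=\ord_{s=y}\tilde C(s)$. Since $x_i\ge b+\frac12$ for $i\le m$, the lemma gives
\begin{equation}\label{e}
e(y)=\iota(y)+\sum_i\ord_{s=y-(d_i-1)/2}L(s,\tau_i).
\end{equation}
Here $\iota(y)=1$ if $y\in\{b-\frac12,b-\frac52,\dots\}$, and $\iota(y)=0$ otherwise. For $b\ge1$ and an integer $c\ge0$, put $\kappa_c=(-1)^{\sum_{0<y<c}e(y)}$.

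\begin{lem}\label{orders}
A term of \eqref{e} is negative only if $b<0$, $y=\frac12-b$ and $\tau_i[d_i]=[-2b]$. If $b\ge1$, then $\kappa_b=\kappa$.
\end{lem}

\begin{proof}
A pole requires $\tau_i[d_i]=[2c]$ and $y=c+\frac12$, so $c\ge-b$. Then $\phi_0$ is of type (II) with $a_1\ge c$, and $b+\frac12\le x_m\le\frac32-a_1$. If $c>-b$, these inequalities force $a_1=c=1-b$ and $\nu=-1$. So $a_2<a_1$ and $\chi_1=1$. This gives $\delta=(-1)^{m-c}=(-1)^k$, contrary to \eqref{nec}.

If $b\ge1$, then $\phi_0$ is of type (I) and its segments consist of positive numbers. So the gamma factors of the $\tau_i$ are finite at the points in \eqref{e}. A completed $L$-function can vanish at a point of $\frac12\Z$ only at the centre. Hence $e(y)=\iota(y)+\sum_{d_i=2y}\ord_{s=1/2}L(s,\tau_i)$. Now $\sum_{0<y<b}\iota(y)=\lceil b/2\rceil\equiv b(b+1)/2 \pmod 2$, and orthogonal root numbers are 1.
\end{proof}

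\subsection{Eisenstein series}

For half-integers $u\le v$, the section $f_{(u+z,u+1+z,\dots,v+z)}$ is induced from $G$ and a character of $\GL_{v-u+1}$. Let $E[u,v](z)$ be the Eisenstein series formed from it on this maximal parabolic subgroup, in degree $m+v-u+1$. Let $Q[u,v]$ be its constant term along $P_0$. The two have the same order at $z=0$.

Write $f_\lambda$ as a word $\langle\lambda_1\rangle\cdots\langle\lambda_r\rangle$, and put $Q[v+1,v]=1$. In the usual formula for the constant term \cite[II.1.7]{MW}, the first letter is $u+z$ or $-v-z$. In the second case it carries the factor $C(v+z)\prod_{u\le y<v}C_0(y+v+2z)$. Therefore
\begin{equation}\label{rec}
Q[u,v]=\langle u+z\rangle\,Q[u+1,v]+\tilde C(v+z)\,\xi(u+v+2z)\,\langle-v-z\rangle\,Q[u,v-1].
\end{equation}
Kudla and Rallis \cite{KR} use a recursion of this kind for Siegel Eisenstein series.

For $u+v\ge1$ we apply \eqref{rec} repeatedly, until the segment is empty or \emph{symmetric}, meaning equal to $[\frac12-c,c-\frac12]$ with $c\ge0$. We call the resulting summands the \emph{terms} of $Q[u,v]$. At each step $u\ne-v$, so different terms cannot cancel at $z=0$. The factors $\xi$ in a term contribute a simple pole if it ends at a symmetric segment. Otherwise they are regular and nonzero.

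\begin{lem}\label{axis}
Let $b\ge1$. Then $Q[\frac12-c,c-\frac12]$ is regular at $z=0$, and it is nonzero there if and only if $\kappa_c=1$.
\end{lem}

\begin{proof}
We may assume $c\ge1$. The series is regular on the unitary axis and satisfies $E(z)=B(z)E(-z)$ \cite[VI.2.1]{MW}, where
\[
B(z)=\prod_{|y|<c}C(y+z)\prod_{-c<y<y'<c}C_0(y+y'+2z).
\]
If $g(s)g(-s)=1$, then $g(y+z)g(-y+z)\to(-1)^{\ord_yg}$ as $z\to0$. So the first product tends to $-\kappa_c$, the sign coming from the pole of $\xi(2s)$. In the second product, $c$ pairs have sum 0, where $C_0=-1$, and $c-1$ pairs have sum 1, where $C_0$ has a simple pole. So it tends to $-1$, and $B(0)=\kappa_c$.

If $\kappa_c=-1$, then $E(0)=0$. If $\kappa_c=1$, the coefficient of $f_{(\frac12-c,\dots,c-\frac12)}$ in the constant term is $1+B(0)=2$.
\end{proof}

The next lemma is a Maass--Selberg argument.

\begin{lem}\label{green}
Suppose that $G$ has a lift $F$. If $a>b$, then $E[\frac12-b,a-\frac12]$ has a pole at $z=0$. If $a=b$, then $\kappa=1$.
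\end{lem}

\begin{proof}
Suppose not, and write $E=E[\frac12-b,a-\frac12]$. Put $U=E(0)$ if $a>b$. If $a=b$, then $E(0)=0$, and we put $U=E'(0)$. The forms $U$ and $F$ have the same real Casimir eigenvalue. So the vector field
\[
W=\langle\nabla U,F\rangle-\langle U,\nabla F\rangle
\]
on $\Sp_{2n}(\Z)\backslash\mathfrak H_n$ has divergence zero.

Let $H$ be the function $\log|\det|$ on $\GL_r$, extended by the Iwasawa decomposition, and put $\sigma=(a-b)/2$. Write the constant term of $F$ along $P$ as $e^{-\sigma H}f$. Up to terms of smaller exponent in $H$, the constant term of $U$ is $e^{\sigma H}f$ if $a>b$, and $(2H+B'(0))f$ if $a=b$.

Every cuspidal exponent $\lambda$ of $U$ is a shuffle of an initial part of $(\frac12-b,\dots,a-\frac12)$ with an initial part of $\mu$. Hence $\sum_{j\le i}(\lambda_j+\mu_j)\le-i(r-i)$ for $i\le r$. Let $\alpha_1,\dots,\alpha_n$ be the logarithms of the simple roots on a Siegel set. By \cite[I.4.1]{MW}, the product of $|W|$ and the volume density is
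\[
O\Bigl((1+|\alpha_r|)^A\exp\bigl(-\varepsilon\textstyle\sum_{i\ne r}\alpha_i\bigr)\Bigr)\qquad\text{for some }A,\varepsilon>0.
\]

The function $h(Z)=\max_{\gamma\in\Sp_{2n}(\Z)}H(\gamma Z)$ on the quotient is Lipschitz, bounded below and proper. So $\int\beta(h-T)\langle W,\nabla h\rangle=0$ for a bump function $\beta\ge0$ and every $T$. Let $T\to\infty$. The region $\sum_{i\ne r}\alpha_i>\sqrt T$ contributes $o(1)$.

On the rest of the support we have $h=H$, and the only identifications come from $P(\Z)$. There $U$ and $F$ may be replaced by the leading terms above, with an exponentially small error \cite[I.2.10]{MW}. Their Wronskian in $H$ is $2\sigma|f|^2$ if $a>b$, and $2|f|^2$ if $a=b$. So the integral tends to a nonzero multiple of the Petersson norm of $G$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{s6}

\subsection{Proof of Theorem \ref{Phi}}

(1) By Lemma \ref{orders}, the only term of $Q[\frac12-b,a-\frac12]$ that can have a pole is the one that always takes the second summand of \eqref{rec}. It is a multiple of $f_{\mu-z}$. By \eqref{e}, it has a pole exactly under the stated conditions, and the pole is simple. The residue is then a nonzero multiple of a lift. Otherwise there is no lift, by Lemma \ref{green}.

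(2) First let $a=b$, so that (N) is empty. The Eisenstein series of all sections are regular at $z=0$, and $\fp^-f_\mu=0$. Hence $E[\frac12-b,b-\frac12](0)$ is holomorphic. If $\kappa=1$, its constant term is $2f_\mu$. If $\kappa=-1$, there is no lift, by Lemma \ref{green}.

Now let $a>b$. All $e(y)$ are nonnegative, and $e(b-\frac12)\ge1$. So the only term of $Q[\frac12-b,a-\frac12]$ that can have a pole is the one ending at $[\frac12-b,b-\frac12]$. By Lemma \ref{axis}, it has a pole exactly when $\kappa=1$ and $e(y)=0$ for $b<y<a$. The last condition is (N). By the case $a=b$, the residue is a multiple of $f_\mu$. Lemma \ref{green} gives the converse.

(3) Consider $E=E[\frac12-a,b-\frac12]$. One term of its constant term is $f_{\mu+z}$. Every other term contains $\tilde C(b-\frac12+z)$, which vanishes at $z=0$. So $E$ is regular there. One of the other terms survives at $z=0$ exactly when, for some $0\le c\le a$,
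\[
\kappa_c=1\quad\text{and}\quad\sum_{c<y<b}e(y)=1 .
\]
If this holds for some $c$, it holds for $c=a$. By \eqref{e} and Lemma \ref{orders}, it is equivalent to the conditions in (3).

If no other term survives, $E(0)$ is a lift. Conversely, suppose that a lift $F$ exists. An exponent of a surviving term begins with negative entries and continues with an exponent of a symmetric segment, whose partial sums are at most 0. Hence $E(0)-F$ is square-integrable, and it is holomorphic by \eqref{cas}. Its constant term is then a multiple of $f_\mu$, so no other term survives. \qed

\subsection{Proof of Theorem \ref{C}}

The first assertions follow from \eqref{dec}. The lift of $G$ has the Satake parameters of
\begin{equation}\label{par}
\phi_0\oplus[2a]\oplus[2b],
\end{equation}
where a term $[2c]$ with $c<0$ means that $[-2c]$ is subtracted. By the theorem of Jacquet and Shalika, the eigenvalues at almost all primes determine this isobaric sum. So the forms $F_\phi$ have distinct eigenvalues.

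If a lift is not square-integrable, then $b\ge a$ and $b\ge1$. Thus $\phi_0$ is of type (I) and has no constituent on $\GL_1$, and \eqref{par} determines $\phi_0$. So these lifts have distinct eigenvalues too.

Suppose finally that \eqref{par} is admissible for such a lift. Then $0\le a<b$, $a_1=b$ and $\chi_1=1$. Since $x_n=\frac12-a$, we must have $b=a+1$. But then $\delta=(-1)^{n-b}=(-1)^k$, contrary to \eqref{nec}. \qed

\subsection{Proof of Theorem \ref{B}}

If $F_\phi$ is not cuspidal, then by Theorem \ref{C} it is the lift of some $G$. We have $a>|b|$, and $\phi$ is given by \eqref{par}. The conditions of the theorem follow from \eqref{nec}, from (N) with $c=a$, and from the fact that $\zeta$ has no zero at a nonnegative integer.

Conversely, assume these conditions. Then $\phi$ is of type (II), and $x_n=\frac12-a$ gives $a_1\in\{a,a+1\}$. If $a_1=a+1$, then $\chi_1=\sgn$. The corresponding $L(s,\tau_i)$ would have a trivial zero at $s=-1=a-d_i/2$. So $a_1=a$ and $\chi_1=1$.

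Likewise, a summand $[2a]$ of $\phi_\infty$ cannot come from a nontrivial $\tau_i$, since then $L(0,\tau_i)=0$. Hence $\chi_2=\sgn$ if $a_2=a$. Moreover, $\epsilon(\tau_i)=1$ when $d_i=2a-1$, because $L(\frac12,\tau_i)\ne0$. Therefore
\begin{equation}\label{same}
\epsilon(\tau_i)^{\min(d_i,2a)}=\epsilon(\tau_i)^{\min(d_i,2a-2)}\quad\text{for all }i.
\end{equation}
By Theorem \ref{C}, it suffices to find a lift with parameter $\phi$.

Suppose first that $a\ge2$ and that $[2a-2]$ is a summand of $\phi$. Then $\nu=1$. By \eqref{same}, removing $[2a]$ and $[2a-2]$ leaves an admissible parameter $\phi_0$ of type (I). The form $G=F_{\phi_0}$ is cuspidal, by the implication already proved. Here $b=a-1$, the sign condition at $[2a-2]$ says that $\kappa=1$, and (N) holds by assumption. So Theorem \ref{Phi}(2) gives the lift.

In the remaining case, let $\phi^-$ be obtained from $\phi$ on replacing $[2a]$ by $[2a-2]$. Its real component is compatible with $X\setminus\{x_n\}$, with the same signs as before. This is immediate if $a_2<a$. If $a_2=a$, the new data are $\chi_1=\sgn$, $a_1=a$, $a_2=a-1$ and $\nu=-1$. The signs of $\sgn[2a]$ and $[2a-2]$ are then $(-1)^{a(a+1)/2}$ and $(-1)^{a(a-1)/2}$, which are the old signs of $\sgn[2a]$ and $[2a]$. By \eqref{same}, $\phi^-$ is admissible in degree $n-1$.

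If $F_{\phi^-}$ is cuspidal, Theorem \ref{Phi}(1) with $b=1-a$ gives the lift. Otherwise $F_{\phi^-}$ is the lift of some $G$. Then $x_{n-1}<0$, so the shape of $X$ gives $k_{n-1}\le k_n+1$. Since $\delta=(-1)^{k_{n-1}-1}$, we get $k_{n-1}=k_n$. The conditions for lifting $G$ to degree $n$ are now those for degree $n-1$, together with (N) at $c=a$. The latter holds by assumption. \qed

\subsection{Degree 2 and liftings}

Let $n=2$ and $\bk=(k+j,k)$. An orthogonal cuspidal representation of $\GL_2(\A)$ has nontrivial quadratic central character, so it is ramified at some prime. This leaves four kinds of parameters.
\begin{itemize}
\item The parameter $[4]$ gives only $\theta$.
\item For $\tau\oplus[2]$, compatibility forces $\delta=-1$. Then $\eta_X(\tau_\infty)=-1$ while the corresponding $\tilde\epsilon_i$ is $1$, so the parameter is never admissible.
\item A compatible cuspidal $\tau$ on $\GL_4$ needs $k\ge3$. Here $\eta_X(\tau_\infty)=-1$ and $\epsilon(\tau)=(-1)^{j+1}$, so $\tau$ is admissible exactly when $j$ is even.
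\item A compatible sum $\tau_g\oplus\tau_f$ needs $k\ge3$. It is admissible exactly when $\delta=(-1)^{k+j-1}=(-1)^{k-1}$.
\end{itemize}
So there are no cusp forms when $k\le2$ or $j$ is odd. With the description of $S_{j+3,2k-6}(\Sp_4(\Z))$ in \cite[\S6.1]{Is}, we recover \eqref{ish}.

\begin{proof}[Proof of Corollary \ref{D}]
The real component of $\tau_g\oplus\tau_f[n-1]$ is of type (I), with segments $\{x_1\}$ and $\{x_2,\dots,x_n\}$. The two signs are $\delta$ and $\delta(-1)^{n/2}$. They equal $\epsilon(\tau_g)=(-1)^{k+j-1}$ and $\epsilon(\tau_f)=(-1)^{k-n/2-1}$, and $\epsilon(\tau_f\times\tau_g)=1$. So the parameter is admissible, and its eigenform is cuspidal by Theorem \ref{B}. Distinct pairs of normalized eigenforms give distinct parameters.
\end{proof}

We end with two examples in the range $k_n\le n$. Both are checked directly from Definition \ref{adm}.

Let $f\in S_l(\SL_2(\Z))$ and $g\in S_{2k-2}(\SL_2(\Z))$ be eigenforms, with $k\ge l+2$ even. Then $\tau_g\oplus(\Sym^2\tau_f)[2]$ is admissible of type (II), with $\chi_1=\sgn$. It gives a cusp form in $S^{+1}_{(k,l+2,l+2,4)}$.

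Let $f\in S_{2k-4}(\SL_2(\Z))$ be an eigenform with $k$ even, so that $\epsilon(\tau_f)=1$. Then $\tau_f[3]\oplus[4]$ is admissible for $\bk=(k,k,k,4,4)$ and $\delta=-1$. Its eigenform is cuspidal if and only if $L(\frac12,\tau_f)=0$. Thus dropping the central values from Theorem \ref{B} would require proving their nonvanishing for all level one eigenforms of root number 1.

\end{document}
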